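\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dbar}{\overline{\partial}}

\title[Calabi-Yau metrics with prescribed tangent cone]{Complete
Calabi-Yau metrics with prescribed tangent cone at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth affine variety which degenerates at infinity
to a Gorenstein Calabi-Yau cone admits a complete Calabi-Yau metric with
that tangent cone at infinity. The singular set of the cone is arbitrary.
The same holds in every ample class on a projective crepant resolution of
such a cone. The proof uses the partial $C^0$-estimate and a comparison
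of solutions at different scales, in place of a gluing construction.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem left open by Yau's theorem~\cite{Yau78} is to decide which
non-compact complex manifolds admit complete Ricci-flat K\"ahler metrics.
For metrics with Euclidean volume growth, necessary conditions come from
the partial $C^0$-estimate. This estimate was proposed by
Tian~\cite{Tian90}, and proved in various settings by
Donaldson-Sun~\cite{DS1}, Chen-Donaldson-Sun~\cite{CDS},
Sz\'ekelyhidi~\cite{Sz16} and Liu-Sz\'ekelyhidi~\cite{LS}, among others.
Using it, Donaldson-Sun~\cite{DS2} showed that the Calabi-Yau spaces which
bubble off from non-collapsed polarized K\"ahler-Einstein manifolds are
affine varieties, and that they degenerate algebraically to their tangent
cones at infinity. In this paper we go in the opposite direction, and
construct the metric from the degeneration.

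We first describe the algebraic data. Fix weights $w_1,\ldots,w_N>0$ for
the coordinates on $\C^N$, and let
$F_s(x)=(s^{w_1}x_1,\ldots,s^{w_N}x_N)$ for $s>0$. Let $T$ be the closure
of the group of rotations $x_i\mapsto e^{\sqrt{-1}w_i\theta}x_i$. Degrees
of polynomials always refer to these weights. We write
$dd^c=\frac{\sqrt{-1}}{2}\partial\dbar$, and
$|\Omega|^2=\sqrt{-1}^{n^2}\Omega\wedge\overline\Omega$ for an $n$-form
$\Omega$.

\begin{defn}\label{defn:cone}
A Calabi-Yau cone is an $F_s$-invariant normal variety $X_0\subset\C^N$ of
dimension $n\geqslant2$, with Gorenstein canonical singularities, together
with
\begin{enumerate}
\item a generator $\Omega_0$ of its canonical sheaf, with
$F_s^*\Omega_0=s^n\Omega_0$,
\item a continuous $T$-invariant function $r$, positive away from the
origin, with $r\circ F_s=sr$, such that $\omega_0=dd^cr^2$ is a smooth
K\"ahler metric on $X_0^{reg}$ satisfying $\omega_0^n=|\Omega_0|^2$.
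\end{enumerate}
An affine variety $X\subset\C^N$ is asymptotic to $X_0$ if the top degree
parts of the polynomials vanishing on $X$ generate the ideal of $X_0$.
\end{defn}

The existence of $r$ is an algebraic condition. By
Collins-Sz\'ekelyhidi~\cite{CoSz} and Li~\cite{CLi} it is equivalent to
K-polystability of the cone (see \cite{EGZ,CGZ} for the continuity of
the potential). If $X$ is asymptotic to $X_0$, then $F_s(X)\to X_0$ as
$s\to0$, and $X$ carries a holomorphic volume form $\Omega$ asymptotic to
$\Omega_0$. We extend $r$ to a continuous homogeneous function on $\C^N$,
positive away from the origin. If $r$ is locally H\"older continuous on
$X_0$, then we choose the extension to be so as well. Our main result is
the following.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth affine variety asymptotic to a Calabi-Yau cone $X_0$.
Then $X$ admits a complete K\"ahler metric $\omega=dd^c\phi$ such that
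\[ \omega^n=|\Omega|^2,\qquad \phi=r^2+O(r^{2-\delta})\ \text{ for some }
\delta>0. \]
It is the only K\"ahler metric satisfying these two conditions. It has
Euclidean volume growth, and its tangent cone at infinity is $X_0$, that
is, the metric completion of $(X_0^{reg},\omega_0)$.
\end{theorem}

When $X_0$ has an isolated singularity the existence is known, through work
of Tian-Yau~\cite{TY}, Bando-Kobayashi~\cite{BK} and
Conlon-Hein~\cite{CH1,CH3}. The first cases with non-isolated
singularities and $X=\C^n$ were treated by Li~\cite{Li19},
Conlon-Rochon~\cite{CR} and Sz\'ekelyhidi~\cite{Sz19}. Further families
were obtained by Firester~\cite{Fir} and Conlon-Rochon~\cite{CR2}, and in
the presence of a large symmetry group by Biquard-Delcroix~\cite{BD} and
Nghiem~\cite{Ngh}. These constructions begin with an approximate solution,
built from model metrics transverse to the singular strata of $X_0$, so
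they require a detailed description of the cone. Sun-Zhang~\cite{SZ}
discuss a conjectural algebraic classification of Calabi-Yau metrics with
Euclidean volume growth, allowing singular cones. Theorem~\ref{thm:main}
gives the existence part of such a classification for Gorenstein cones.

We also treat other K\"ahler classes. By an ample class on a
quasi-projective manifold we mean a positive real combination of first
Chern classes of ample line bundles.

\begin{theorem}\label{thm:classes}
Let $X$ be asymptotic to a Calabi-Yau cone $X_0$, and let $\pi:M\to X$ be
a projective crepant resolution. Assume one of the following:
\begin{enumerate}
\item $X$ is smooth, so that $M=X$,
\item $X=X_0$,
\item $r$ is locally H\"older continuous.
\end{enumerate}
Then every ample class on $M$ contains a complete K\"ahler metric with
$\omega^n=|\pi^*\Omega|^2$, with Euclidean volume growth, and with tangent
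cone $X_0$ at infinity.
\end{theorem}

Case (2) was known for isolated singularities by van
Coevering~\cite{vC} and Goto~\cite{Goto}, for quotient singularities by
Joyce~\cite{Joyce}, and for a class of cones with orbifold links by
Conlon-Degeratu-Rochon~\cite{CDR}. We will show that (1) implies (3). We
expect (3) to hold for every cone, but we do not prove this. The following
two consequences are derived in Section~\ref{sec:cor}.

\begin{cor}\label{cor:examples}
\begin{enumerate}
\item Let $V\subset\C^m$ be a Calabi-Yau cone which is a complete
intersection of $k$ homogeneous polynomials of degrees greater than one.
Then $\C^m$ admits a complete Calabi-Yau metric with tangent cone
$\C^k\times V$ at infinity.
\item On a projective crepant resolution of a Gorenstein affine toric
variety with a torus fixed point, each ample class contains a complete
Calabi-Yau metric with Euclidean volume growth.
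\end{enumerate}
\end{cor}

The idea of the proof is as follows. We solve a Dirichlet problem on each
set $\{r<R\}$, obtaining potentials $u_R$ with $|u_R-r^2|\leqslant
R^{2-a}$ for some $a>0$. By itself this gives no useful bound on a fixed
compact set. However $u_R$ and $u_{2R}$ solve the same equation on the
same manifold, so their difference is modelled on a harmonic function on
the cone. Harmonic functions of subquadratic growth on the cone are
pluriharmonic. It follows that, modulo pluriharmonic functions, the
difference is at most $C(\rho/R)^{2-a/2}R^{2-a}$ on $\{r<\rho\}$. These
errors are summable over dyadic $R$, and so the metrics converge.

Decay estimates of this kind were introduced by Sz\'ekelyhidi~\cite{Sz20}
to prove uniqueness. They were used by Chiu-Sz\'ekelyhidi~\cite{CSz} and
Zhang~\cite{Zhang} to study the asymptotics of given metrics, and for
complete metrics the uniqueness in Theorem~\ref{thm:main} is due to
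Chiu~\cite{Chiu}. To prove existence in this way we need two further
ingredients. The first is the polynomial rate $R^{-a}$, which must be
obtained with no description of the singular set. This rests on the
H\"older continuity of $r$, which we deduce from the partial
$C^0$-estimate. The second is a mean value inequality that depends only on
a $C^0$ bound for the potential, since we have no a priori control of
distances for the metrics $dd^cu_R$.

Section~\ref{sec:background} sets up the degeneration and collects the
results that we use. Section~\ref{sec:cone} concerns functions on the
cone. The decay estimate is proved in Section~\ref{sec:decay}, and the
potential is constructed in Section~\ref{sec:potential}. In
Section~\ref{sec:complete} we show that it defines a smooth complete
metric.

\section{Background}\label{sec:background}

Throughout, $K$ is a compact subset of $\C^N$. The letters $C,A$ denote
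large constants and $a$ denotes a small one. They may depend on $K$ and
change from line to line, but they do not depend on $s$. We write $B_\rho$
for the set $\{r<\rho\}$, in $\C^N$ or in any space mapping to $\C^N$.

We begin by placing the varieties $X_s=F_s(X)$ in an algebraic family.
Take a Gr\"obner basis of the ideal of $X$ for a monomial order refining
the degree. Write $w=\sum_{j=1}^mc_jw^j$ with $c_j>0$, where the $w^j$ are
integer vectors in the Lie algebra of $T$. We take their directions so
close to that of $w$ that they are positive, and select the same top
degree parts of the Gr\"obner basis. Homogenizing the basis with respect
to $w^j$, using a new variable $t_j$ for each $j$, defines a flat family
\[ \mathcal{X}\subset\C^N\times\C^m\longrightarrow\C^m, \]
equivariant for an action of $(\C^*)^m$. Its fiber over $0$ is $X_0$, its
fiber over $(s^{c_1},\ldots,s^{c_m})$ is $X_s$, and the standard monomials
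give a basis for the coordinate ring of every fiber. Every orbit has the
origin in its closure, so all fibers are Gorenstein and canonical. The
relative canonical module is graded and invertible, so $\Omega_0$ extends
to a homogeneous generator of it. We write $\Omega$ for this generator and
for its restriction to $X=X_1$, and we let $\mu_s=|\Omega|^2$ on $X_s$.
Then $F_s^*\mu_s=s^{2n}\mu_1$.

For $I\subset\{1,\ldots,N\}$ with $|I|=n$, the ratio $J_I=dx_I/\Omega$ is
a regular function on $\mathcal{X}$. The $J_I$ have no common zero at
smooth points of the fibers. We can therefore choose a tuple $\sigma$ of
homogeneous polynomials whose zero set in $\mathcal{X}$ is the union of
the singular sets of the fibers, and such that
$|\sigma|\leqslant C\max_I|J_I|$ on compact sets.

We will use the following consequences of \L ojasiewicz's inequality and
the implicit function theorem. Here $\tau$ is small.
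\begin{itemize}
\item[(L1)] The set $X_s\cap K$ lies within distance $Cs^a$ of $X_0$. On
$\{|\sigma|>\tau\}$ the convergence $(X_s,\mu_s)\to(X_0,\mu_0)$ is smooth.
\item[(L2)] Let $Z$ be an algebraic set, and let $p\in Z\cap K$ have
distance at least $\tau$ from the singular set of $Z$. On the ball of
radius $\tau^A$ about $p$ there is a holomorphic retraction $P_p$ to $Z$,
with $|P_p(x)-x|\leqslant\tau^{-A}\mathrm{dist}(x,Z)$. If $Z=X_0$ and $s$
is less than a fixed power of $\tau$, then $X_s$ is a smooth graph over
$X_0$ there, and $|P_p^*\mu_0/\mu_s-1|\leqslant\tau^{-A}s^a$ on it.
\end{itemize}

The next estimate is known for one-parameter families (see
Di Nezza-Guedj-Guenancia~\cite{DGG}). We need several parameters, because
the weights may be irrational.

\begin{prop}\label{prop:integrable}
There is an $\epsilon>0$ such that
$\int_{X_s\cap K}|\sigma|^{-2\epsilon}\mu_s\leqslant C$ for all
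$s\in[0,1]$.
\end{prop}
\begin{proof}
Let $\mathfrak{a}$ be the ideal generated by $\sigma$, and let
$H_j=\{t_j=0\}$. For small $\epsilon$ the pair
$(X_0,\mathfrak{a}^{2\epsilon})$ is log canonical. By inversion of
adjunction~\cite{Kaw}, applied $m$ times,
$(\mathcal{X},\sum H_j,\mathfrak{a}^{2\epsilon})$ is log canonical near
the origin, and so everywhere by equivariance. Take a log resolution which
is an isomorphism away from $\{\sigma=0\}$. Each divisor over
$\{\sigma=0\}$ then has positive log discrepancy for
$(\mathcal{X},\sum H_j,\mathfrak{a}^{\epsilon})$.

Choose local coordinates $(y,z)$ on the resolution, where the $y_j$ define
those strict transforms of the $H_j$ that meet the chart. In these
coordinates
\[ |\sigma|^{-2\epsilon}|\Omega|^2\prod_{j=1}^m\Big|\frac{dt_j}{t_j}\Big|^2
\leqslant C\prod_j\Big|\frac{dy_j}{y_j}\Big|^2\prod_i|z_i^{a_i-1}dz_i|^2,
\qquad a_i>0, \]
and $t_j/y_j$ is a unit times a monomial in $z$. For fixed $z$, a
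condition $\tau_j\leqslant|t_j|\leqslant2\tau_j$ confines $\log|y_j|$ to
an interval of bounded length. So the integral of the left side over the
part of $\mathcal{X}$ with $x\in K$ and
$\tau_j\leqslant|t_j|\leqslant2\tau_j$ is bounded independently of
$\tau_j\leqslant1$. The fibers over this box differ from the fiber over
$(\tau_1,\ldots,\tau_m)$ by a compact set of elements of $(\C^*)^m$. After
enlarging $K$ this gives the estimate for $s>0$. The case $s=0$ follows
from Fatou's lemma.
\end{proof}

\begin{prop}\label{prop:sub}
There is a $\gamma>0$ with the following property. For any Borel set
$E\subset X_s\cap K$ there is a continuous plurisubharmonic function
$\psi$ near $K$, such that $-C\mu_s(E)^\gamma\leqslant\psi\leqslant0$, and
$(dd^c\psi)^n\geqslant\mathbf{1}_E\,\mu_s$ on $X_s^{reg}$.
\end{prop}
\begin{proof}
Divide $E\cap X_s^{reg}$ into sets $E_I$ on which $|J_I|$ is largest. Let
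$p_I:\C^N\to\C^n$ be the coordinate projection, and let $g_I(z)$ be the
sum of $|J_I|^{-2}$ over $E_I\cap p_I^{-1}(z)$. The number of terms is
bounded by the usual degree of $X$. By
Proposition~\ref{prop:integrable} and the Cauchy-Schwarz inequality,
\[ \int_{\C^n}g_I^{1+\epsilon/2}|dz|^2\leqslant
C\int_E|\sigma|^{-\epsilon}\mu_s\leqslant C\mu_s(E)^{1/2}. \]
By Ko\l odziej~\cite{Kol}, on a large ball in $\C^n$ there is a continuous
plurisubharmonic solution of $(dd^c\psi_I)^n=g_I|dz|^2$ with zero boundary
values, and $|\psi_I|^n\leqslant C\Vert g_I\Vert_{L^{1+\epsilon/2}}$. We
take $\psi=\sum_I\psi_I\circ p_I$.
\end{proof}

Next we fix a representative of the given ample class on $M$. Embed $M$
in $\C^N\times\prod\mathbf{P}^{m_j}$ using $\pi$ and powers of the line
bundles. Take the closure in $\mathbf{P}^N\times\prod\mathbf{P}^{m_j}$,
and resolve its singularities without changing $M$. This gives a
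projective manifold $\overline M$ mapping to $\mathbf{P}^N$, on which $M$
is the preimage of $\C^N$. The class is the restriction of an ample real
class on $\overline M$. We represent the latter by a K\"ahler form
$\beta=\sum a_j\theta_j$, where $a_j>0$ and $\theta_j=-dd^c\log|e|^2$ for
local frames $e$ of Hermitian line bundles $L_j\to\overline M$. For the
zero class on $M=X$, the form $\beta$ has a potential on $X$ of
logarithmic growth.

The map $\pi$ is an isomorphism over $X^{reg}$, and $X$ is affine. So
there are algebraic sections $e_{ji}$ of $L_j^{-1}$ over $M$ which
generate it over $X^{reg}$. The function
$b=\sum_ja_j\log\sum_i|e_{ji}|^2$ is smooth over $X^{reg}$, and
\begin{equation}\label{eq:b}
dd^cb\geqslant\beta,\qquad b\leqslant C\log(2+|x|).
\end{equation}
On $\overline M$ it is a difference of functions with analytic
singularities. This has two consequences for large $R$.
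\begin{itemize}
\item[(B1)] For fixed $\tau>0$ we have $|b|\leqslant C\log R$ at points of
$B_{4R}$ where $|\sigma|\geqslant\tau$ at the corresponding point of
$X_{1/R}$. This is \L ojasiewicz's inequality.
\item[(B2)] If $\beta+dd^cu\geqslant0$ and $u+b\leqslant r^2+\kappa$ on
$B_{2R}$, then
\[ u\leqslant r^2+\kappa+C\log R+R^2m(R)\quad\text{on }B_R. \]
Here $m(R)$ is the largest oscillation of $r^2$ on Euclidean balls of
radius $R^{-1}$ with centers in $B_2\subset\C^N$.
\end{itemize}
To see (B2), apply the sub-mean value inequality to $u$ on a coordinate
ball of radius $R^{-A}$ in $\overline M$. For large $A$ the image of this
ball in $X_{1/R}$ has diameter less than $R^{-1}$, while the average of
$|b|$ over it is at most $C\log R$.

We write $M_s$ for the manifold $M$ equipped with the map $F_s\circ\pi$ to
$X_s$, the form $\beta_s=s^2\beta$, and the volume form $\mu_s$. A
\emph{solution} on an open subset of $M_s$ is a smooth function $u$ with
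\[ \beta_s+dd^cu>0,\qquad(\beta_s+dd^cu)^n=\mu_s. \]
The metric $\beta_s+dd^cu$ is then Ricci flat. If $u$ is a solution on
$B_\rho\subset M_s$, then $\rho^{-2}u$ is a solution on
$B_1\subset M_{s/\rho}$. By Guan-Li~\cite{GL}, if $D$ is a relatively
compact smooth domain and $v\in C^\infty(\overline D)$ satisfies
$\beta_s+dd^cv>0$ and $(\beta_s+dd^cv)^n\geqslant\mu_s$, then there is a
solution $u\geqslant v$ on $\overline D$ with the same boundary values.

\begin{prop}\label{prop:savin}
Let $s_j\to0$, and let $u_j$ be solutions on $B_1\subset M_{s_j}$ with
$\sup|u_j-r^2|\to0$. Then $\beta_{s_j}+dd^cu_j\to\omega_0$ smoothly on
compact subsets of $B_1\cap X_0^{reg}$.
\end{prop}
\begin{proof}
Using (L1), we work on a fixed small coordinate ball, which we shrink as
needed. On it $0\leqslant\beta\leqslant dd^cb$ and
$|b|\leqslant C|\log s|$. So $\beta$ has mass at most $C|\log s|$, and it
has a potential $p$ with $\Vert p\Vert_{L^1}\leqslant C|\log s|$. Both $p$
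and $b-p$ are plurisubharmonic, so they are bounded above by $C|\log s|$.
It follows that $|p|\leqslant C|\log s|$.

The functions $u_j+s_j^2p$ therefore converge uniformly to $r^2$, and they
solve Monge-Amp\`ere equations whose right sides converge smoothly to
$\mu_0$. Savin's theorem~\cite{Savin} says that such solutions, when they
are sufficiently close in $C^0$ to a fixed smooth solution, satisfy
interior estimates of all orders. The result follows.
\end{proof}

Finally we state the partial $C^0$-estimate in the form that we need.

\begin{theorem}[Donaldson-Sun~\cite{DS1}]\label{thm:DS}
Given $n$ and $\nu>0$ there are $l_0,c>0$ with the following property.
Let $(Y^n,\omega)$ be a complete K\"ahler-Einstein manifold with
$|\Ric|\leqslant1$, where $\omega=dd^c\Phi$, and suppose that
$\mathrm{Vol}(B(y,1))\geqslant\nu$. Then there are a positive integer
$l\leqslant l_0$ and a holomorphic function $f$ with
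\[ \int_Y|f|^2e^{-l\Phi}\omega^n=1,\qquad|f(y)|^2e^{-l\Phi(y)}\geqslant c.
\]
\end{theorem}

In \cite{DS1} the manifolds are compact. The proof in Section 3 of that
paper uses only the convergence theory for non-collapsed balls and
H\"ormander's estimate, so it applies to complete manifolds as well. See
also \cite{Sz20}.

\section{Functions on the cone}\label{sec:cone}

We first show how to move plurisubharmonic functions from $X_0$ to $X_s$.
Qualitative extension results go back to Richberg~\cite{Rich}, but we need
a rate.

\begin{prop}\label{prop:transplant}
Let $u$ be a continuous function on $\C^N$ which is plurisubharmonic on
$X_0$. For small $s$ there are continuous plurisubharmonic functions $v_s$
near $X_s\cap K$, such that $\sup_{X_s\cap K}|v_s-u|\to0$ as $s\to0$. If
$u$ is H\"older continuous, then this supremum is at most $s^a$. If
$u=r^2$, then we can also arrange that $(dd^cv_s)^n\geqslant\mu_s$ on
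$X_s^{reg}\cap K$.
\end{prop}
\begin{proof}
We claim the following, for any algebraic set $Z\subset X_0$ and any $K$.
Given a small $\delta$, there are $\eta>0$ and a continuous
plurisubharmonic function $v$ on the $\eta$-neighborhood of $Z\cap K$ with
$|v-u|\leqslant\delta$. If $u$ is H\"older continuous, then $\eta$ can be
taken to be a fixed power of $\delta$. It is enough to achieve
$|v-u|\leqslant5\delta$.

We use induction on $\dim Z$. Let $Z'$ be the singular set of $Z$. By
induction, applied to a larger compact set, we have a function $v'$ with
$|v'-u|\leqslant\delta$ on the $\tau$-neighborhood of $Z'$, where we can
assume $\tau\leqslant\delta$. Let $g$ be a tuple of polynomials defining
$Z'$, scaled so that $|g|\leqslant1$ near $K$. For a fixed $\ell$ we have
$|g|\geqslant\tau^\ell$ wherever the distance to $Z'$ is at least
$\tau/2$.

Let $Z''=Z\cap K\cap\{|g|\geqslant\tau^{11\ell}\}$. By (L2) the
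retractions $P_p$, for $p\in Z''$, are defined on balls of radius
$\rho=\tau^A$. Choose a finite $\rho/4$-dense set of points $p\in Z''$,
and let $\delta'=\delta/C$ for a large fixed $C$. Choose $\eta$ so small
that $|u\circ P_p-u|\leqslant\delta'\rho^2/20$ within distance $\eta$ of
$Z$. On the $\eta$-neighborhood of $Z''$ define
\[ v''(x)=\max_{p\,:\,|x-p|<\rho}
\Big(u(P_p(x))+\delta'\big(|x|^2-|x-p|^2\big)\Big). \]
Each term is plurisubharmonic. Some term has $|x-p|\leqslant\rho/3$, and
it exceeds all those with $|x-p|\geqslant\rho/2$. So $v''$ is continuous
and plurisubharmonic, and $|v''-u|\leqslant\delta$. If $Z'$ is empty we
take $g=1$ and $v=v''$. Otherwise let
\[ v=\max\Big\{v'-4\delta,\ \ v''+\frac{\delta}{\ell|\log\tau|}\log|g|
\Big\}. \]
The first term is used where the distance to $Z'$ is less than $\tau$, and
the second where $|g|>\tau^{10\ell}$. Where the distance is at least
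$\tau/2$, the second term is at least $u-2\delta$, so it is the larger
one. Where $|g|\leqslant\tau^{9\ell}$, it is at most $u-8\delta$, so it is
the smaller one. Hence $v$ is continuous and plurisubharmonic, and
$|v-u|\leqslant5\delta$. In the H\"older case all the parameters can be
taken to be powers of $\delta$. This proves the claim, and with (L1) it
gives the first two statements.

Now let $u=r^2$ and $Z=X_0$. Outside the $\tau$-neighborhood of $Z'$, the
function $v$ is a maximum of terms $r^2\circ P_p+h$ with $h$
plurisubharmonic. By (L2) we have $(dd^cv)^n\geqslant(1-\delta)\mu_s$ on
this part of $X_s$, once $s$ is less than a fixed power of $\tau$. On the
remaining part $E$ we have $|\sigma|\leqslant C\tau$, so
$\mu_s(E)\leqslant C\tau^{2\epsilon}$ by
Proposition~\ref{prop:integrable}. We take $v_s=(1+2\delta)v+\psi$, with
$\psi$ from Proposition~\ref{prop:sub}.
\end{proof}

\begin{remark}
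When $u=r^2$ we can smooth $v_s$. Multiply it by a constant slightly
larger than one, and apply Richberg's regularization~\cite{Rich} on $M_s$.
This uses local convolutions and regularized maxima. By the concavity of
$\det^{1/n}$, these preserve a lower bound for the Monge-Amp\`ere measure
up to an arbitrarily small loss. We obtain a smooth $v$, as close to $v_s$
as we like, with $\beta_s+dd^cv>0$ and $(\beta_s+dd^cv)^n\geqslant\mu_s$.
If $X$ is smooth we can do the same without $\beta_s$, after adding a
small multiple of $|x|^2$.
\end{remark}

The next result shows that case (1) of Theorem~\ref{thm:classes} is
contained in case (3). The idea of deriving H\"older estimates from the
partial $C^0$-estimate is due to Guo-Song-Sturm~\cite{GSS}, who treat
smoothable projective varieties.

\begin{prop}\label{prop:holder}
If some smooth variety $X$ is asymptotic to $X_0$, then $r$ is locally
H\"older continuous on $X_0$.
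\end{prop}
\begin{proof}
We work with $\Phi=-\log(1-r^2)$, which satisfies
$(dd^c\Phi)^n=e^{(n+1)\Phi}\mu_0$ on $B_1\cap X_0^{reg}$.

\emph{Step 1. Smooth approximations.} By the Remark there are smooth
strictly plurisubharmonic $v$ on $X_s\cap B_2$ with
$(dd^cv)^n\geqslant\mu_s$ and $|v-r^2|\to0$ as $s\to0$. We can assume that
$1$ is a regular value. By Cheng-Yau~\cite{CY}, the domain $\{v<1\}$ has a
complete K\"ahler-Einstein metric $dd^c\Phi_s$, with
$(dd^c\Phi_s)^n=e^{(n+1)\Phi_s}\mu_s$ and $\Phi_s\to\infty$ at the
boundary. For $\kappa>0$ the function $-\frac{n}{n+1}\log(1+\kappa-v)-1$
is a subsolution. So
\begin{equation}\label{eq:CYlower}
\Phi_s\geqslant-\frac{n}{n+1}\log(1-v)-1.
\end{equation}
Near a compact subset of $B_1\cap X_0^{reg}$, comparison with the
hyperbolic metrics of coordinate balls bounds $\Phi_s$ from above. Yau's
Schwarz lemma~\cite{YauS} gives $dd^c\Phi_s\geqslant C^{-1}dd^c|x|^2$.
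With the equation and the Evans-Krylov estimate, these show that a
subsequence converges smoothly on $B_1\cap X_0^{reg}$ to a solution
$\Phi_0$. Being plurisubharmonic, $\Phi_0$ is locally bounded above on the
normal space $B_1\cap X_0$. By \eqref{eq:CYlower} it is bounded below, and
it tends to infinity as $r\to1$.

The functions $\Phi^\lambda=-\log(1-r^2/\lambda)-\frac{n}{n+1}\log\lambda$
solve the same equation. Apply the maximum principle on $X_0^{reg}$ to
$\Phi^\lambda-\Phi_0+\kappa\log|\sigma|$ for $\lambda>1$, and to
$\Phi_0-\Phi^\lambda+\kappa\log|\sigma|$ for $\lambda<1$. Letting
$\kappa\to0$ and $\lambda\to1$ we find $\Phi_0=\Phi$.

\emph{Step 2. Peaked functions.} Any two points of
$B_{1/2}\cap X_0^{reg}$ are joined in this set by a path whose
$dd^c\Phi$-length is uniformly bounded, since we can pass close to the
vertex. By Step 1 and volume comparison, the metrics $dd^c\Phi_s$ are
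non-collapsed at each such point for small $s$, with a constant
independent of the point. Apply Theorem~\ref{thm:DS} to $k\,dd^c\Phi_s$,
for a real number $k\geqslant k_0$. At non-collapsed points the mean value
inequality bounds $|f|^2e^{-lk\Phi_s}$ in terms of the $L^2$-norm.
Letting $s\to0$, we obtain a fixed $c\in(0,1)$ with the following
property. For each $x\in B_{1/2}\cap X_0^{reg}$ and $k\geqslant k_0$ there
are $k'\in[k,l_0k]$ and a holomorphic $f$ on $B_{1/2}\cap X_0$ with
\begin{equation}\label{eq:peak}
|f|^2\leqslant e^{k'\Phi},\qquad|f(x)|^2\geqslant c\,e^{k'\Phi(x)}.
\end{equation}

\emph{Step 3. Iteration.} Let $p:X_0\to\C^n$ be a finite linear
projection, of degree $d$. Let $\varrho(x,y)$ be the infimum of the
diameters of $p(\Gamma)$, over paths $\Gamma\subset X_0$ from $x$ to $y$.
This is a metric inducing the usual topology. By \L ojasiewicz's
inequality for the inner distance, $\varrho(x,y)\leqslant C|x-y|^a$ on
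compact sets.

Let $W$ be the component containing $x$ of the preimage of the
$\delta$-ball about $p(x)$. It lies in the $\varrho$-ball of radius
$2\delta$. A holomorphic function $f$ on $W$ is a root of a monic
polynomial of degree at most $d$, whose coefficients are holomorphic on
the $\delta$-ball and are controlled by $\sup_W|f|$. The Cauchy estimates,
and the H\"older continuity of roots along a path, give
\begin{equation}\label{eq:roots}
|f(y)-f(x)|\leqslant C\theta^{1/d}\sup_W|f|\quad\text{if }
\varrho(x,y)\leqslant2\theta\delta,\quad\theta<1/4.
\end{equation}

Suppose that $|\Phi-\Phi(x)|\leqslant m\leqslant1$ on the $\varrho$-ball
of radius $2\delta$ about a regular point $x$, and that this ball lies in
$B_{1/2}$. Use \eqref{eq:peak} with $k=k_1/m$, where
$k_1=k_0+2\log(4/c)$. Then $|f|^2\leqslant c^{-1}e^{l_0k_1}|f(x)|^2$ on
$W$. By \eqref{eq:roots} there is a fixed $\theta$ such that
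$|f(y)|\geqslant|f(x)|/2$ when $\varrho(x,y)\leqslant2\theta\delta$. For
such $y$, \eqref{eq:peak} gives
\[ \Phi(y)\geqslant\Phi(x)-k^{-1}\log(4/c)\geqslant\Phi(x)-m/2. \]
We can exchange $x$ and $y$, and pass to singular points by continuity.
Thus an oscillation bound $m$ at distance $2\delta$ improves to $m/2$ at
distance $2\theta\delta$, on a set that is smaller by $4\delta$. We start
from $m=1$ and a small $\delta$, and iterate. This shows that $\Phi$ is
H\"older continuous on $B_{1/4}$. By homogeneity $r$ is locally H\"older
continuous.
\end{proof}

Let $\mathcal{P}$ be the finite dimensional space of real parts of
polynomials on $\C^N$ of degree less than 2. Subquadratic harmonic
functions are known to be pluriharmonic on cones with smooth links
\cite{CH1,HS}, and on tangent cones \cite{Chiu}. We give a proof using
H\"ormander's estimate, which needs no control of the metric near the
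singular set.

\begin{prop}\label{prop:harmonic}
There is a constant $C_0$ with the following property. If $h$ is harmonic
on $B_1\cap X_0^{reg}$ and $|h|\leqslant1$, then there is a
$p\in\mathcal{P}$ with $|p|\leqslant C_0$ on $B_1\subset\C^N$, and
\[ \int_{B_\rho}|h-p|^2\mu_0\leqslant C_0\rho^{2n+4}\quad\text{for all }
\rho\leqslant1. \]
\end{prop}
\begin{proof}
The metric $\omega_0$ is the cone over $L=\{r=1\}\cap X_0^{reg}$. Scale
$\sigma$ so that $|\sigma|<e^{-1}$ on $B_3$, and let
$q=-\log(-\log|\sigma|)$. Then $dq\wedge d^cq\leqslant dd^cq$, so by the
Chern-Levine-Nirenberg inequality $q$ has finite Dirichlet energy on
$B_2$. Truncating $q$ gives cutoff functions which vanish near the
singular set, tend to 1, and have energy tending to zero. Restricting them
to a suitable level set of $r$ gives such functions on $L$. It follows
that $H^1(L)=H^1_0(L)$, and that bounded harmonic functions have finite
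energy on annuli.

Let $\Delta_L$ be the Friedrichs Laplacian, and define $\mathcal{D}
\geqslant0$ by $\mathcal{D}(\mathcal{D}+2n-2)=-\Delta_L$. We regard $h$ as
a bounded function of $\rho\in(0,1)$ with values in $L^2(L)$. Projecting
to bounded spectral intervals and solving the resulting ordinary
differential equation, we get $h(\rho)=(2\rho)^{\mathcal{D}}h(1/2)$ for
$\rho\leqslant1/2$. So it is enough to show that the spectral subspace of
$\mathcal{D}$ for $[0,2)$ is spanned by restrictions of homogeneous
polynomials of degree less than 2 and their conjugates. We then define $p$
by projecting $h(1/2)$ to this subspace.

The torus $T$ commutes with $\mathcal{D}$, so we can work in the subspace
of $L^2(L)$ given by one character. On it the Reeb field $Jr\partial_r$
acts by $\sqrt{-1}k$, and after conjugating we can assume $k\geqslant0$.
Holomorphic functions with this character are homogeneous polynomials of
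degree $k$. Their restrictions to $L$ are eigenfunctions of $\mathcal{D}$
with eigenvalue $k$.

Let $d<2$ be in the spectrum. Take $g\neq0$ in the spectral subspace for a
small interval about $d$, and let $f=r^dg$. We use $L^2$-norms for the
measure $e^{-r^2}\mu_0$, normalized so that
$|\partial f|^2+|\dbar f|^2=\frac12|\nabla f|^2$. Integration by parts
gives $\Vert\partial f\Vert^2-\Vert\dbar f\Vert^2=k\Vert f\Vert^2$.
Integration in $r$ gives $\Vert\nabla f\Vert^2=(2d+o(1))\Vert f\Vert^2$ as
the interval shrinks. Hence
\begin{equation}\label{eq:dbar}
\Vert\dbar f\Vert^2=\Big(\frac{d-k}{2}+o(1)\Big)\Vert f\Vert^2,
\end{equation}
with no error term if $g$ is an eigenfunction for $d$.

If $d\neq k$, then $f$ is orthogonal to all holomorphic functions. The
manifold $X_0^{reg}$ admits a complete K\"ahler metric, $\omega_0$ is
Ricci flat, and the weight satisfies $dd^cr^2=\omega_0$. So the
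$L^2$-estimate~\cite{Dem} gives
$\Vert f\Vert^2\leqslant\Vert\dbar f\Vert^2$. This contradicts
\eqref{eq:dbar}, since $d-k<2$. Therefore $d=k$, and this is an isolated
point of the spectrum. By \eqref{eq:dbar} the corresponding functions $f$
are holomorphic. They extend to $X_0$ by normality.
\end{proof}

\section{The decay estimate}\label{sec:decay}

For a K\"ahler metric $\omega$ we write $\Delta_\omega=\tr_\omega dd^c$.
The following result is our substitute for the mean value inequality.
Auxiliary Monge-Amp\`ere equations were used for a related purpose by
Guo-Phong-Sturm~\cite{GPS}.

\begin{prop}\label{prop:growth}
There is an $\epsilon_0>0$ with the following property. Let
$s\leqslant\epsilon_0$, let $u$ be a solution on $B_1\subset M_s$ with
$|u-r^2|\leqslant\epsilon_0$, and let $\omega=\beta_s+dd^cu$. Suppose that
$h\geqslant0$ is continuous and bounded on $B_1$, with
$\Delta_\omega h\geqslant0$ and $\mu_s(\{h>0\})\leqslant\epsilon_0$. Then
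\[ \sup_{B_{1/2}}h\leqslant\frac{1}{100}\sup_{B_1}h. \]
\end{prop}
\begin{proof}
Define
\begin{equation}\label{eq:chi}
\chi=r^2\ \text{ for }r\leqslant\tfrac12,\qquad
\chi=\tfrac14\big(1+\log(4r^2)\big)\ \text{ for }r\geqslant\tfrac12.
\end{equation}
This is a convex increasing function of $\log r$, so it is
plurisubharmonic on $X_0$. We have $\chi\leqslant r^2$, and
$r^2-\chi\geqslant c_0>0$ for $r\geqslant3/4$. Let $\chi_s$ be the
approximation of $\chi$ given by Proposition~\ref{prop:transplant}. Let
$\psi$ be given by Proposition~\ref{prop:sub} for $E=\{h>0\}$. Let
$\delta=c_0/500$, and choose $\epsilon_0$ so small that $|u-r^2|$,
$|\chi_s-\chi|$ and $|\psi|$ are at most $\delta$. Then the function
\[ q=u-\chi_s-\psi+2\delta \]
satisfies $q\geqslant0$ on $B_1$, $q\geqslant c_0$ outside $B_{3/4}$, and
$q\leqslant5\delta$ on $B_{1/2}$.

We have $\Delta_\omega u\leqslant n$ and $\Delta_\omega\chi_s\geqslant0$.
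On the open set $E$ we have $(dd^c\psi)^n\geqslant\omega^n$, so the
arithmetic-geometric mean inequality gives $\Delta_\omega\psi\geqslant n$
in the sense of distributions. Thus $\Delta_\omega q\leqslant0$ on $E$.
The function $h-c_0^{-1}q\sup_{B_1}h$ is subharmonic on $E$, and it is
non-positive outside $E\cap B_{3/4}$. By the maximum principle it is
non-positive everywhere, which gives the result.
\end{proof}

For a function $h$ on $B_\rho\subset M_s$, define
\[ \Vert h\Vert_\rho=\rho^{-2}\inf_{p\in\mathcal{P}}\sup_{B_\rho}|h-p|. \]
This is invariant under the rescaling of solutions described in
Section~\ref{sec:background}.

\begin{prop}\label{prop:decay}
Given $\alpha>0$ there are $\theta\in(0,1/2]$ and $\epsilon_1>0$ with the
following property. Let $s\leqslant\epsilon_1$, and let $u,u'$ be
solutions on $B_1\subset M_s$ with
$\Vert u-r^2\Vert_1,\Vert u'-r^2\Vert_1\leqslant\epsilon_1$. Then
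\[ \Vert u'-u\Vert_\theta\leqslant\theta^{-\alpha}\Vert u'-u\Vert_1. \]
\end{prop}
\begin{proof}
We will choose $\theta$ at the end. Suppose that no $\epsilon_1$ works.
Then there are $s_j\to0$ and solutions $u_j,u_j'$ violating the
conclusion. After adding elements of $\mathcal{P}$ we can assume that both
converge uniformly to $r^2$, and that
$m_j=\sup_{B_1}|u_j'-u_j|$ satisfies
$0<m_j\leqslant2\Vert u_j'-u_j\Vert_1$. Let $h_j=(u_j'-u_j)/m_j$, and let
$\omega_j,\omega_j'$ be the two metrics. Since they have the same volume
form,
\[ \Delta_{\omega_j}h_j\geqslant0,\qquad\Delta_{\omega_j'}h_j\leqslant0,
\qquad dd^ch_j\wedge\sum_{l=0}^{n-1}\omega_j^l\wedge(\omega_j')^{n-1-l}=0.
\]
By Proposition~\ref{prop:savin} and the last equation, a subsequence of
$h_j$ converges locally uniformly on $B_1\cap X_0^{reg}$ to a harmonic
function $h$ with $|h|\leqslant1$. Let $p$ be given by
Proposition~\ref{prop:harmonic}, and define
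\[ S(\rho)=\limsup_{j\to\infty}\ \sup_{B_\rho}|h_j-p|. \]

Fix $\Lambda$ with $C_0\Lambda^{-2}<\epsilon_0$, and let $\rho\leqslant1$.
By Proposition~\ref{prop:integrable}, the sets $\{|\sigma|<\tau\}$ have
uniformly small measure for small $\tau$. Together with
Proposition~\ref{prop:harmonic} and Chebyshev's inequality, this shows
that for large $j$
\[ \mu_{s_j}\big(B_\rho\cap\{|h_j-p|>\Lambda\rho^2\}\big)\leqslant
\epsilon_0\rho^{2n}. \]
We rescale $B_\rho$ to $B_1$, and apply Proposition~\ref{prop:growth} to
$(h_j-p-\Lambda\rho^2)_+$ using $\omega_j$, and to
$(p-h_j-\Lambda\rho^2)_+$ using $\omega_j'$. This gives
\[ S(\rho/2)\leqslant\Lambda\rho^2+S(\rho)/100. \]
Since $S(1)\leqslant1+C_0$, we get $S(2^{-k})\leqslant C_14^{-k}$, where
$C_1$ depends only on $C_0$ and $\Lambda$. Choose $\theta=2^{-k}$ with
$\theta^{-\alpha}>2C_1$. Then the conclusion holds for large $j$, which is
a contradiction.
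\end{proof}

\section{Construction of the potential}\label{sec:potential}

From now on we assume that either $r$ is locally H\"older continuous, or
$X=X_0$. By Proposition~\ref{prop:holder} this covers all cases of
Theorems~\ref{thm:main} and~\ref{thm:classes}. We write $M=M_1$ and
$\mu=\mu_1$.

\begin{prop}\label{prop:approx}
There are $a>0$ and solutions $u_R$ on $B_R\subset M$, for large $R$, such
that
\begin{enumerate}
\item $\sup_{B_R}|u_R-r^2|=o(R^2)$, and this is $O(R^{2-a})$ if $r$ is
H\"older continuous,
\item for each fixed $\lambda>1$ we have
$\sup_{B_R}|u_{\lambda R}-u_R|=O(R^{2-a})$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $s=R^{-1}$. Let $v$ be the smooth subsolution on $B_4\subset M_s$
given by Proposition~\ref{prop:transplant} and the Remark after it. In the
H\"older case $|v-r^2|\leqslant s^a$. If $X=X_0$, then $r^2$ is itself a
subsolution, and smoothing it we can take $|v-r^2|\leqslant s^2$. Choose a
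regular value $c\in[9,10]$, and let $D=\{v<c\}$. Let $u\geqslant v$ be the
solution on $D$ with boundary value $c$.

We need an upper bound for $u$. By \eqref{eq:b} and the maximum principle,
for a suitable $C$ the function
\[ \hat u=u+s^2b-Cs^2|\log s| \]
is plurisubharmonic, and $\hat u\leqslant c$ on $D$. We regard it as a
function on $X_s$. On the regular set it is smooth, and
$(dd^c\hat u)^n\geqslant\mu_s$. We scale $\sigma$ so that
$|\sigma|\leqslant1$ on $D$.

\emph{The H\"older case.} Let $\delta$ be small. We will show that
\begin{equation}\label{eq:upper}
\hat u\leqslant r^2+C\delta\quad\text{on }D,
\end{equation}
provided that $s$ is less than a fixed power of $\delta$. This is clear on
the collar $D'=D\cap\{r^2\geqslant c-\delta\}$. Choose $\eta$, a power of
$\delta$, such that $r^2$ varies by at most $\delta/2$ on Euclidean
$\eta$-balls. For small $s$, the $\eta$-ball in $X_s$ about a point of
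$D\setminus D'$ lies in $D$. By Proposition~\ref{prop:integrable} we can
choose $\tau\leqslant\eta$, again a power of $\delta$, so that
$D\cap\{|\sigma|<\tau\}$ has Euclidean volume at most $\delta\eta^{2n}$.
Let
\[ S=\sup_{D\cap\{|\sigma|\geqslant\tau\}}(\hat u-r^2)_+. \]
For $x\in D\setminus D'$, the function $(\hat u-r^2(x)-\delta-S)_+$ is
plurisubharmonic and bounded by $c$ on the $\eta$-ball about $x$, and it
vanishes where $|\sigma|\geqslant\tau$. The sub-mean value inequality on
analytic subsets of $\C^N$ therefore gives
\begin{equation}\label{eq:S}
\hat u-r^2\leqslant S+C\delta\quad\text{on }D.
\end{equation}
Consider the function
\[ G=\hat u-r^2+\frac{C_1\delta}{|\log\tau|}\log|\sigma|+\delta|x|^2. \]
If $S>0$, then $\sup G\geqslant S-C_1\delta$. On $D'$ we have
$G\leqslant C\delta$. Where $|\sigma|\leqslant\tau^2$, \eqref{eq:S} gives
$G\leqslant S+C\delta-2C_1\delta$. Fix $C_1$ larger than these constants
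$C$, and suppose that $S>2C_1\delta$. Then $G$ has its maximum at a point
$p\in D\setminus D'$ with $|\sigma(p)|>\tau^2$.

Let $\rho=\tau^A\leqslant\eta$, and suppose that $s$ is less than a
sufficiently high power of $\delta$. By (L1) and (L2), on the $\rho$-ball
about $p$ in $X_s$ there is a smooth plurisubharmonic function $h$ with
\[ (dd^ch)^n<\mu_s,\qquad|h-r^2|<\delta\rho^2/2. \]
Indeed we can take the pullback of $r^2$ under a retraction, multiplied by
a constant slightly less than one. The function
$G-\delta|x-p|^2+r^2-h$ is larger at $p$ than on the boundary of the ball,
so it has an interior maximum. But it equals $\hat u-h$ plus a
plurisubharmonic function, so at that maximum
$dd^c\hat u\leqslant dd^ch$. This contradicts
$(dd^c\hat u)^n\geqslant\mu_s$. Hence $S\leqslant2C_1\delta$, and
\eqref{eq:upper} follows from \eqref{eq:S}.

We now take $\delta$ to be a small power of $s$, and let $u_R=R^2u$. By
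\eqref{eq:upper} and (B2) we have $|u_R-r^2|\leqslant CR^{2-a}$ on $B_R$.
This gives both (1) and (2).

\emph{The case $X=X_0$.} For $\kappa\in(0,1)$, the function
$\hat u+\kappa\log|\sigma|-(1-\kappa)r^2$ has no interior maximum. Letting
$\kappa\to0$ we get $\hat u\leqslant r^2+s^2$. So $U_R=R^2u$ is a solution
on $B_{2R}\subset M$, with
\begin{equation}\label{eq:log}
r^2-1\leqslant U_R\leqslant r^2-b+C\log R.
\end{equation}
Let $u_R=U_{R^2}$. By (B2), both $u_R$ and $u_{\lambda R}$ are within
$o(\rho^2)$ of $r^2$ on $B_\rho$, uniformly for $\rho\in[R,R^2]$. In
particular (1) holds.

Let $S(\rho)=\sup_{B_\rho}|u_{\lambda R}-u_R|$. By \eqref{eq:log}, (B1)
and Proposition~\ref{prop:integrable}, we have
$|u_{\lambda R}-u_R|\leqslant C\log R$ on $B_\rho$ outside a set of
measure $\epsilon_0\rho^{2n}$. The difference is subharmonic for one of
the two metrics and superharmonic for the other. So
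Proposition~\ref{prop:growth} gives
\[ S(\rho/2)\leqslant C\log R+S(\rho)/100\quad\text{for }\rho\in[R,R^2].
\]
Since $S(R^2)\leqslant R^4$ and $100>2^4$, iterating gives
$S(R)\leqslant C\log R$. This proves (2).
\end{proof}

\begin{prop}\label{prop:potential}
There is a continuous function $\phi$ on $M$ with
$\beta+dd^c\phi\geqslant0$ and $(\beta+dd^c\phi)^n=\mu$, such that
$\phi=r^2+o(r^2)$. If $r$ is H\"older continuous, then
$\phi=r^2+O(r^{2-\delta})$ for some $\delta>0$.
\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:decay} with $\alpha=a/2$. Let
$R_j=\theta^{-j}$ and $u_j=u_{R_j}$. By Proposition~\ref{prop:approx} we
have $\Vert u_{j+1}-u_j\Vert_{R_j}\leqslant C_1R_j^{-a}$. We claim that
there is a $j_0$ such that
\begin{equation}\label{eq:cauchy}
\Vert u_{l+1}-u_l\Vert_{R_j}\leqslant C_1R_j^{-a/2}R_l^{-a/2}
\quad\text{for all }l\geqslant j\geqslant j_0.
\end{equation}
Fix $k$. We prove \eqref{eq:cauchy} for $j\leqslant l<k$ by descending
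induction on $j$. The case $l=j$ is known. If \eqref{eq:cauchy} holds for
$j+1$, then summing it gives
\[ \Vert u_l-r^2\Vert_{R_{j+1}}\leqslant
\Vert u_{j+1}-r^2\Vert_{R_{j+1}}+CR_{j+1}^{-a}\quad\text{for }
j+1\leqslant l\leqslant k. \]
The right side is less than $\epsilon_1$ for $j\geqslant j_0$, where $j_0$
does not depend on $k$. So for $j+1\leqslant l<k$,
Proposition~\ref{prop:decay} applies to $u_l$ and $u_{l+1}$ on
$B_{R_{j+1}}$. This gives \eqref{eq:cauchy} for $j$, and proves the claim.

Let $\tilde u_l\in u_l+\mathcal{P}$ be orthogonal to $\mathcal{P}$ in
$L^2(B_{R_{j_0}},\mu)$. An element of $\mathcal{P}$ vanishing on this set
vanishes on $M$, and $\mathcal{P}$ is finite dimensional. So
\eqref{eq:cauchy} implies that the $\tilde u_l$ converge locally uniformly
on $M$. The limit $\phi$ solves the equation in the sense of
Bedford-Taylor. Moreover there are $p_j\in\mathcal{P}$ with
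\[ |\phi-u_j-p_j|\leqslant CR_j^{2-a}\quad\text{on }B_{R_j}. \]

It remains to estimate $p_j$. By Proposition~\ref{prop:approx}(2) we have
$|p_{j+1}-p_j|\leqslant CR_j^{2-a}$ on $B_{R_j}$. Let $d<2$ be the largest
degree occurring in $\mathcal{P}$. On $X$, each $p\in\mathcal{P}$ is the
real part of a combination of standard monomials of degree at most $d$,
with real constant term. Such a function vanishes on $X_0\cap B_1$ only if
its coefficients are zero. So for small $s$ its supremum on $X_s\cap B_1$
is comparable to the size of its coefficients. After rescaling, this gives
\[ \sup_{X\cap B_{R'}}|p|\leqslant C(R'/R)^d\sup_{X\cap B_R}|p|
\quad\text{for large }R\text{ and }R'\geqslant R. \]
Applying this to the differences $p_{j+1}-p_j$ and summing, we get
$|p_k|\leqslant CR_k^{2-\delta}$ on $B_{R_k}$, for any positive
$\delta<\min\{a,2-d\}$. The result now follows from
Proposition~\ref{prop:approx}(1).
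\end{proof}

\section{Smoothness and completeness}\label{sec:complete}

Let $\omega=\beta+dd^c\phi$. Adding a constant, we can assume that
$\phi\geqslant0$. To show that $\omega$ is smooth we approximate it by
metrics on $\overline M$, in the spirit of Berman's regularization of
envelopes~\cite{Ber19}.

\begin{prop}\label{prop:smooth}
The function $\phi$ is smooth, and $\omega$ is a K\"ahler metric with
$\tr_\omega\beta\leqslant Ce^{A\phi}$.
\end{prop}
\begin{proof}
Let $\ell=\log(1+|x|^2)$. The form $dd^c\ell$ extends to a smooth
semipositive form on $\overline M$. Write $\beta^n=e^f\mu$. Since $\pi$ is
crepant, $f$ is smooth on $M$. We have $|f|\leqslant C(1+\ell)$, and
$dd^cf$ extends smoothly to $\overline M$. Fix a small $\kappa>0$.

\emph{Step 1. Barriers with logarithmic growth.} Let $\chi$ be as in
\eqref{eq:chi}. Choose $\Lambda$, and then $C_1$, so that
$\Lambda\ell-C_1>\chi+1$ outside a compact subset of $\C^N$, and
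$\Lambda\ell-C_1\leqslant r^2/2$ everywhere. Let $\chi_s$ approximate
$\chi$ on a larger compact set, as in Proposition~\ref{prop:transplant}.
Then $\max\{\chi_s,\Lambda\ell-C_1\}$ extends to a plurisubharmonic
function $U_s$ on $X_s$, equal to $\Lambda\ell-C_1$ near infinity. As
$s\to0$ we have $U_s\geqslant\chi-o(1)$ everywhere,
$U_s\leqslant r^2+o(1)$ on $B_2$, and $U_s\leqslant r^2/2$ outside $B_2$.

With $R=s^{-1}$ define $U=R^2(U_s\circ F_s\circ\pi-\kappa/8)$ on $M$.
Since $\phi=r^2+o(r^2)$, we can choose $R\geqslant\kappa^{-1}$ so large
that
\[ \begin{gathered}
U+|f|\leqslant\phi\ \text{ on }M,\qquad U\geqslant0\ \text{ outside }
B_{R/2},\\
U-|f|>(1-\kappa)\phi\ \text{ where }r=R/2.
\end{gathered} \]
On $B_{R/2}$ let
\[ V=\max\{(1-\kappa)\phi,\,U-f\},\qquad W=\max\{(1-\kappa)\phi,\,U\}, \]
and extend these by $U-f$ and $U$ respectively. Then $V\leqslant\phi$,
$W\geqslant0$ and $\beta+dd^cW\geqslant0$. Also $dd^cV\geqslant-C\beta$,
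with $C$ independent of $\kappa$. With $\Lambda'=\Lambda R^2$, the
functions $V+f-\Lambda'\ell$ and $W-\Lambda'\ell$ extend continuously to
$\overline M$. By Richberg's theorem there is a $V'$ with
$V-\kappa\leqslant V'\leqslant V$ and $dd^cV'\geqslant-C\beta$, such that
$V'+f-\Lambda'\ell$ is smooth on $\overline M$.

\emph{Step 2. The approximating metrics.} By the theorem of Aubin and
Yau~\cite{Aub,Yau78}, there is a K\"ahler metric
$\omega'=\beta+\Lambda'dd^c\ell+dd^c\psi$ on $\overline M$ with
$(\omega')^n=e^{\psi-(V'+f-\Lambda'\ell)}\beta^n$. In terms of
$\Phi=\Lambda'\ell+\psi$, this reads
\[ (\beta+dd^c\Phi)^n=e^{\Phi-V'}\mu\quad\text{on }M. \]
Let $c_\kappa=\kappa-n\log(1-\kappa)$. Then $W-c_\kappa$ is a subsolution
of this equation. Indeed, on $B_{R/2}$ the Monge-Amp\`ere measure of
$(1-\kappa)\phi$ is at least $(1-\kappa)^n\mu$, and
$V'\geqslant(1-\kappa)\phi-\kappa$. The Monge-Amp\`ere measure of $U$ is
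at least $\beta^n=e^f\mu$, and $V'\geqslant U-f-\kappa$. The comparison
principle on $\overline M$ gives $\Phi\geqslant W-c_\kappa$.

On the other hand the set $\{\Phi>\phi\}$ is relatively compact in $M$,
and on it $(\omega')^n>\mu=\omega^n$, since $V'\leqslant\phi$. By the
comparison principle this set is empty. In summary
\begin{equation}\label{eq:Phi}
-c_\kappa\leqslant\Phi\leqslant\phi\ \text{ on }M,\qquad
\Phi\geqslant(1-\kappa)\phi-c_\kappa\ \text{ on }B_{R/2}.
\end{equation}

\emph{Step 3. The second order estimate.} We have
\[ \Ric(\omega')=-2(\omega'-\beta-dd^cV')\geqslant-2\omega'-C\beta. \]
The Chern-Lu inequality gives
$\Delta_{\omega'}\log\tr_{\omega'}\beta\geqslant-C-C\tr_{\omega'}\beta$,
with $C$ independent of $\kappa$. Since
$\Delta_{\omega'}\Phi=n-\tr_{\omega'}\beta$, for $A=C+1$ we get
\[ \Delta_{\omega'}(\log\tr_{\omega'}\beta-A\Phi)\geqslant
\tr_{\omega'}\beta-C-An. \]
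The function on the left has a maximum on $M$, because
$\tr_{\omega'}\beta$ is bounded and $\Phi\to\infty$ at infinity. Using
\eqref{eq:Phi} we obtain $\tr_{\omega'}\beta\leqslant Ce^{A\phi}$. On
$B_{R/2}$ we also have $(\omega')^n\leqslant e^{\kappa\phi+\kappa}\mu$. So
on each compact set the metrics $\omega'$ are uniformly equivalent to
$\beta$ as $\kappa\to0$, while $\Phi\to\phi$ by \eqref{eq:Phi}. Hence
$\omega$ is locally bounded and satisfies the stated estimate. By
Wang~\cite{Wang}, a solution of the Monge-Amp\`ere equation with bounded
Laplacian and smooth positive right side is $C^{2,\alpha}$. It is then
smooth by the Schauder estimates.
\end{proof}

The exponential bound is too weak to imply completeness, but
Proposition~\ref{prop:growth} improves it.

\begin{prop}\label{prop:complete}
The metric $\omega$ is complete and has Euclidean volume growth. Its only
tangent cone at infinity is the metric completion of
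$(X_0^{reg},\omega_0)$.
\end{prop}
\begin{proof}
Let $x_i$ be a coordinate function which is not constant on $X$. Since
$\omega$ is Ricci flat, $\log|\nabla x_i|$ is subharmonic. Let
\[ S(R)=\sup_{B_R}\ \log_+\big(R^{1-w_i}|\nabla x_i|\big). \]
By Propositions~\ref{prop:savin} and~\ref{prop:integrable}, for large $R$
the function $R^{1-w_i}|\nabla x_i|$ is bounded by a fixed constant on
$B_R$, outside a set of measure $\epsilon_0R^{2n}$. So
Proposition~\ref{prop:growth} gives $S(R/2)\leqslant C+S(R)/100$. By
Proposition~\ref{prop:smooth} we have $S(R)\leqslant CR^2$. Iterating from
$2^kR$ down to $R$ and letting $k\to\infty$, we get $S(R)\leqslant C$.

This means that the maps $(B_{2R},R^{-2}\omega)\to X_{1/R}\subset\C^N$ are
uniformly Lipschitz. So any path from $\{r=R\}$ to $\{r=2R\}$ has length
at least $R/C$. Since $r$ is proper on $M$, the metric is complete.

By Proposition~\ref{prop:savin}, the metrics $R^{-2}\omega$, viewed on
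$X_{1/R}$, converge smoothly to $\omega_0$ on compact subsets of
$X_0^{reg}$. Fix $p\in X_0^{reg}$ with $r(p)=1$, and points $p_R\in M$
whose images in $X_{1/R}$ converge to $p$. Following the ray through $p$,
we see that the distance from $p_R$ to $p_{R/2}$ is at most $CR$. So $p_R$
is within distance $CR$ of a fixed base point $o$. The ball of radius $R$
about $p_R$ has volume at least $R^{2n}/C$, and hence the volume growth is
Euclidean.

Let $Z$ be a pointed Gromov-Hausdorff limit of $(M,R^{-2}\omega,o)$, along
a sequence $R\to\infty$. The maps to $X_{1/R}$ subconverge to a locally
Lipschitz map $P:Z\to X_0$. By the smooth convergence, $P$ is a bijection
and a local isometry over $X_0^{reg}$. Since the metrics are Ricci flat
and non-collapsed, Cheeger-Colding theory~\cite{CC} shows that the regular
set $Z_{reg}$ is a connected K\"ahler manifold on which the convergence is
smooth, and that $Z$ is its metric completion. The map $P$ is holomorphic
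on $Z_{reg}$. So $X_0^{reg}$ is the complement in $Z_{reg}$ of the proper
analytic subset $\{\sigma\circ P=0\}$. Removing such a subset does not
change the metric completion.
\end{proof}

Propositions~\ref{prop:potential}, \ref{prop:smooth}
and~\ref{prop:complete} prove Theorem~\ref{thm:classes}. For
Theorem~\ref{thm:main} we use the zero class. Then $\beta$ has a potential
of logarithmic growth, which can be absorbed in $\phi$, and $r$ is
H\"older continuous by Proposition~\ref{prop:holder}. Only the uniqueness
remains. Suppose that $\phi$ and $\phi'$ are two solutions on $M$, both
equal to $r^2+O(r^{2-\delta})$. Apply Proposition~\ref{prop:decay} with
$\alpha=\delta/2$, and let $R_j=\theta^{-j}$. For large $j$ and all $k>j$
we get
\[ \Vert\phi'-\phi\Vert_{R_j}\leqslant(R_k/R_j)^{\delta/2}
\Vert\phi'-\phi\Vert_{R_k}\leqslant CR_k^{-\delta/2}. \]
Letting $k\to\infty$, we see that $\phi'-\phi$ is pluriharmonic. This
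proves Theorem~\ref{thm:main}.

\section{Proof of Corollary~\ref{cor:examples}}\label{sec:cor}

\begin{proof}
For (1), let $V=\{f_1=\ldots=f_k=0\}$. Give weight one to the coordinates
$z_1,\ldots,z_k$ on $\C^k$. Then $X_0=\C^k\times V$ is a Calabi-Yau cone
with the product metric. Consider
\[ X=\{(z,x)\in\C^k\times\C^m\,:\,z_j=f_j(x)\text{ for }j=1,\ldots,k\}, \]
which is isomorphic to $\C^m$. Since $\deg f_j>1$, the top degree parts of
these equations are the $f_j$, up to sign. They form a regular sequence,
so they generate the ideal of all top degree parts. Thus $X$ is asymptotic
to $X_0$, and Theorem~\ref{thm:main} applies.

For (2), a Gorenstein affine toric variety has canonical singularities. If
it has a torus fixed point, then by Berman~\cite{Ber23} it is a Calabi-Yau
cone for a suitable choice of weights. The result follows from case (2) of
Theorem~\ref{thm:classes}.
\end{proof}

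\end{document}
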